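\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pmset}{\{\pm 1\}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\norm}[1]{\| #1 \|}
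\newcommand{\inn}[1]{\langle #1 \rangle}

\title{Approximating Polynomial Threshold Functions\\ with Quasi-Polynomial Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for each fixed $d$, every degree-$d$ polynomial threshold function
on $\pmset^n$ is $\epsilon$-close to the sign of a degree-$d$ integer polynomial
whose squared coefficients sum to at most
$n^d \cdot 2^{\poly(\log(1/\epsilon))}$. For $d \geq 2$, the previous bound, due
to Diakonikolas and Kane, had an Ackermann-type dependence on $1/\epsilon$. By
known lower bounds, neither the exponent of $n$ nor the quasi-polynomial form of
the dependence on $\epsilon$ can be improved. The proof cuts the cube into rings
on which the defining polynomial has roughly constant magnitude, and rescales
each ring. To do this without raising the degree we prove an extension theorem:
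on almost all of the set where a polynomial is bounded, it agrees exactly with a
polynomial of the same degree and small norm.
\end{abstract}

\section{Introduction}
A degree-$d$ polynomial threshold function (PTF) labels the points
$x \in \pmset^n$ by $\sign(p(x))$, where $p$ is a real polynomial of degree at
most $d$. Halfspaces are the case $d=1$. One can always take $p$ to have integer
coefficients, and the sum of their squares is then called the \emph{weight} of
$p$. The weight controls, for example, the number of mistakes made by the
Perceptron algorithm and the cost of simulating the function with majority
gates. Unfortunately it can be enormous: some degree-$d$ PTFs need weight
$n^{\Omega(n^d)}$ in every degree-$d$ representation \cite{Has94,Pod09}. This
leads to the problem of \emph{low-weight approximation}: how much weight is
needed if we keep the degree but allow errors on an $\epsilon$ fraction of the
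cube?

For halfspaces, a series of papers \cite{Ser07,DS13,DDFS14} showed that the
answer is linear in $n$ and quasi-polynomial in $1/\epsilon$. Much less is known
for $d \geq 2$. Diakonikolas and Kane \cite{DK19} proved a bound of the form
$n^d \cdot F_d(1/\epsilon)$, where $F_d$ grows like level $d+O(1)$ of the
Ackermann hierarchy, while the known lower bound on $F_d$ is only
quasi-polynomial. We prove a quasi-polynomial upper bound in every degree.

\begin{theorem}
\label{thm:weights}
For every $d$ there is a constant $C$ such that the following holds. For every
degree-$d$ PTF $f : \pmset^n \to \pmset$ and every $\epsilon \in (0,1/4]$, there
is an integer polynomial $q$ of degree at most $d$ and weight at most
$n^d \cdot 2^{\log^C(1/\epsilon)}$ with $\bP[\sign(q(x)) \neq f(x)] \leq \epsilon$.
\end{theorem}

Weight $\widetilde\Omega(n^d)$ is necessary even for a small constant $\epsilon$
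\cite{DSTW14}. When $\epsilon = 2^{-n-1}$ every approximator is exact, so the
lower bounds of \cite{Has94,Pod09} force $C > d$. What remains open is the best
value of $C$, which we do not try to optimize.

We obtain Theorem \ref{thm:weights} by rounding a representation that has a large
\emph{margin}. In this form the result does not involve $n$ at all. Here
$\norm{q}_2 = \bE[q(x)^2]^{1/2}$, which is the Euclidean norm of the coefficient
vector of $q$.

\begin{theorem}
\label{thm:margin}
For every $d$ there is a constant $C$ such that, for every degree-$d$ PTF $f$ and
every $\epsilon \in (0,1/4]$, some polynomial $q$ of degree at most $d$ satisfies
\[
  \norm{q}_2 \leq 2^{\log^C(1/\epsilon)}
  \qquad\text{and}\qquad
  \bP[f(x)q(x) \geq 1] \geq 1-\epsilon \,.
\]
\end{theorem}

The obstacle is that a polynomial on the cube can be far smaller than its norm on
most inputs. Our main tool says that the part of a polynomial that is visible at
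a given scale can be cut out by a polynomial whose norm is not much larger than
that scale.

\begin{theorem}[Extension Theorem]
\label{thm:extension}
For every $d$ there is a constant $C$ such that, for every polynomial $p$ of
degree at most $d$ on $\pmset^n$ and every $\epsilon \in (0,1/4]$, some
polynomial $r$ of degree at most $d$ satisfies
\[
  \norm{r}_2 \leq 2^{\log^C(1/\epsilon)}
  \qquad\text{and}\qquad
  \bP\big[\, |p(x)| \leq 1 \text{ and } r(x) \neq p(x) \,\big] \leq \epsilon \,.
\]
\end{theorem}

\subsection{Related Work}
Servedio \cite{Ser07} approximated halfspaces with weight
$n \cdot 2^{\widetilde O(1/\epsilon^2)}$, Diakonikolas and Servedio \cite{DS13}
with weight $\poly(n) \cdot 2^{\widetilde O(1/\epsilon^{2/3})}$, and De
\emph{et al.} \cite{DDFS14} with weight $n \cdot 2^{O(\log^3(1/\epsilon))}$. We
claim no improvement for $d=1$. The method of finding an anticoncentrated
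representation and then rounding it comes from \cite{Ser07,DS13}. For $d \geq 2$,
Diakonikolas \emph{et al.} \cite{DSTW14} achieve weight
$n^d \cdot 2^{(d/\epsilon)^{O(d)}}$, but their approximator has degree
$(d/\epsilon)^{O(d)}$. For fixed $d$, Theorem \ref{thm:weights} improves both
the degree and the weight.

The closest work is \cite{DK19}. There the weight bound is deduced from a robust
form of Chow's theorem, which says that a bounded function whose low-degree
Fourier coefficients are very close to those of a PTF is close to that PTF. The
authors suggest that the true dependence in their theorem is quasi-polynomial.
Theorem \ref{thm:weights} is the weight bound that would follow from this. We
prove it directly, and make no claim about the robust Chow theorem itself (see
Remark \ref{remark:chow}). A central step in \cite{DK19}, which goes back to
Goldberg \cite{Gol06} and \cite{DDFS14} for $d=1$, is that most near-zeros of a
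polynomial are exact zeros of another polynomial. Theorem \ref{thm:extension} is
a quantitative statement of this kind, the other polynomial being $p-r$.

Our plan resembles that of Harms' halfspace tester for rotation-invariant
distributions \cite{Har19}. He shows that the center of mass of a halfspace is
informative when the defining linear form is not concentrated in a short
interval, a condition he measures by the \emph{width}. When the width is small
because the distribution lives on many scales, he cuts space into dyadic rings,
discards the light ones, rescales the rest, and checks that the pieces are
consistent. We apply similar steps to the dyadic level sets of $|p|$. The new
difficulty is that all of the rescaling must be carried out by one polynomial of
degree $d$.

Several ingredients have precedents. Lemma \ref{lemma:hitting} is the
second-moment argument for random subcubes of Amireddy \emph{et al.}
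\cite{ABPSS24}, and our use of it resembles the decision list compression of
Lovett, Wu and Zhang \cite{LWZ20}. Comparing a polynomial with its gradient, as in
\S\ref{subsection:coordinates}, is an idea of Kane \cite{Kan14}, and bounding
weights with Cramer's rule is classical \cite{MTT61}. Lemma \ref{lemma:products}
is an inverse Littlewood--Offord theorem. In degree 1 it is close to results of
Tao and Vu \cite{TV09}, and in higher degree it is analogous to the partition rank
theorems of Janzer \cite{Jan20} and Mili\'cevi\'c \cite{Mil19} over finite
fields. See \cite{JKSW25,Gre26} for recent work on the polynomial
Littlewood--Offord problem. Our proof of Lemma \ref{lemma:products} does not use
these results.

\section{Outline \& Sketch of the Construction}
Section \ref{section:preliminaries} fixes notation and lists the known facts that
we use. The rest of the paper builds the polynomial $q$ of Theorem
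\ref{thm:margin} from an arbitrary representation $f = \sign(p)$.

In \S\ref{section:rings} we divide the cube into the rings
$\{2^{j-1} < |p| \leq 2^j\}$ and show that $b = \poly(\log(1/\epsilon))$ of them
carry almost all of the measure. Call their indices $j_1 < \dots < j_b$. The gaps
between these indices may be arbitrarily large, and we want to shrink them.
Theorem \ref{thm:extension} gives a polynomial $r_t$ of small norm that equals
$2^{-j_t}p$ on almost all of the first $t$ rings. We take
$q = \sum_t \lambda^t r_t$ for a quasi-polynomial $\lambda$. On ring $t$, the
later terms have the correct sign, and term $t$ outweighs the earlier ones.

Most of the work is in proving Theorem \ref{thm:extension}. In
\S\ref{section:low dimension} we prove it with a bound that is also
quasi-polynomial in $n$. The proof is an induction on the degree, for which we
generalize from one polynomial to a \emph{system} of pointwise linear constraints
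on several polynomials. We show that the approximate solutions of a system are
close to combinations of a few integer solutions. To lower the degree, we compare
the values of a polynomial at points that differ only in a small set $L$ of
coordinates. The monomials that avoid $L$ cancel, which leaves a system of lower
degree. In \S\ref{subsection:consistency} we choose $L$ so that the solutions of
this smaller system are \emph{consistent} along all the other coordinates.

Finally, \S\ref{section:general} removes the dependence on $n$. We find one set of
$\poly(1/\epsilon)$ coordinates such that, for most $x$, fixing these coordinates
according to $x$ leaves a polynomial whose norm is not much more than $|p(x)|$.
The result of \S\ref{section:low dimension} is then applied to these coordinates
alone.

\section{Preliminaries and Notation}
\label{section:preliminaries}
We write $\mu$ for the uniform measure on a cube, and $\bP,\bE$ refer to $\mu$
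unless stated otherwise. Logarithms are base 2 and $\sign(0)=1$. Error parameters
lie in $(0,1/4]$. For $k \geq 2$, $\poly(k)$ denotes a quantity bounded by $k^C$.
Here, and in $O(\cdot)$, the constant depends only on the degree.

Polynomials are regarded as functions on the cube, and their degree is that of the
multilinear representation. \emph{Degree $d$} always means degree at most $d$, and
a polynomial of negative degree is zero. We write $x^U = \prod_{i \in U} x_i$ and
$x_H = (x_i)_{i \in H}$. The vector $\phi(x) = (x^U)_{|U| \leq d}$ has at most
$(n+1)^d$ entries, and the polynomials of degree $d$ are the linear functions of
$\phi(x)$. A vector-valued polynomial has degree $d$ if each of its coordinates
does. For vectors, $\norm{\cdot}$ is the Euclidean norm. For a function or a tuple
of functions, $\norm{\cdot}_\infty$ is the largest absolute value that occurs.

\subsection{Polynomials on the Cube}
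For $p$ of degree $d$ on $\pmset^n$, let $\partial_i p$ be the partial derivative
of its multilinear representation. Parseval's identity gives
\begin{equation}
\label{eq:poincare}
  \Var[p] \leq \sum_i \bE[(\partial_i p)^2] \leq d \cdot \bE[p^2] \,.
\end{equation}
We use three published results.

\begin{proposition}[Small-set expansion, {\cite[\S 9.5]{OD14}}]
\label{prop:sse}
Let $x,x' \in \pmset^n$ each be uniform, with the pairs $(x_i,x_i')$ independent
and $\bE[x_ix_i'] = \rho$. For any set $E$,
$\bP[x \in E,\, x' \in E] \leq \mu(E)^{2/(1+|\rho|)}$.
\end{proposition}
This is usually stated for $\rho \geq 0$. The general case follows because the
left side is a polynomial in $\rho$ with nonnegative coefficients.

\begin{proposition}[Weak anticoncentration, {\cite[\S 2.2]{Kan14}}]
\label{prop:pz}
If $p$ has degree $d$ then $\bP[\,|p(x)| \geq \norm{p}_2/2\,] \geq 9^{-d}/2$.
\end{proposition}

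\begin{proposition}[Noise sensitivity, {\cite[Corollary 3]{Kan14}}]
\label{prop:noise}
Let $f$ be a degree-$d$ PTF, and obtain $x'$ from a uniform $x$ by flipping each
coordinate independently with probability $\delta \in (0,1/2)$. Then
$\bP[f(x) \neq f(x')] = O(\delta^{1/3})$.
\end{proposition}
Kane's bound is $\sqrt\delta$ up to logarithmic factors. Any positive power of
$\delta$ would do for us.

\subsection{Bases and Determinants}
The next two propositions are standard, and are proved in the appendix. The basis
in the first is known as an Auerbach basis or a barycentric spanner.

\begin{proposition}
\label{prop:spanner}
Every finite family of vectors in a real vector space has a linearly independent
subfamily such that each vector of the family is a linear combination of the
subfamily with coefficients in $[-1,1]$.
\end{proposition}

\begin{proposition}
\label{prop:cramer}
Let $k \geq 2$ and let $M$ be an integer matrix with at most $k$ columns,
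linearly independent rows (possibly none), and entries bounded by $2^k$ in
absolute value. Then there are an integer $\Delta \neq 0$ and integer matrices
$B,Z$ with entries bounded by $2^{\poly(k)}$ such that $MZ = 0$ and
$\Delta I = Z + BM$.
\end{proposition}

\section{Rings}
\label{section:rings}
The goal of this section is to show that a polynomial lives on few scales. This is
easy on a cube of small dimension, and we transfer it to $\pmset^n$ by sampling.

\subsection{Random Subcubes}
\begin{definition}[$m$-Cube]
An \emph{$m$-cube} is a map $\psi : \pmset^m \to \pmset^n$ of the form
$\psi(y)_i = s_i y_{h(i)}$, where $s \in \pmset^n$ and $h : [n] \to [m]$. It
\emph{hits} a set $E$ if its image meets $E$. A \emph{random} $m$-cube has $s$ and
$h$ uniform and independent.
\end{definition}
If $p$ has degree $d$ then so does $p \circ \psi$.

\begin{lemma}
\label{lemma:hitting}
If $\mu(E) = \alpha > 0$ and $m \geq \ln^2(1/\alpha)$, then a random $m$-cube hits
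$E$ with probability at least $1/15$.
\end{lemma}
\begin{proof}
Let $Y$ be the fraction of points $y$ with $\psi(y) \in E$, so $\bE[Y] = \alpha$.
For fixed $y,y'$, the pair $\psi(y),\psi(y')$ is distributed as in Proposition
\ref{prop:sse} with $\rho = \inn{y,y'}/m$. Put $\theta = 2\ln(1/\alpha)$. Since
$2/(1+|\rho|) \geq 2-2|\rho|$,
\[
  \bE[Y^2] \leq \alpha^2\, \bE_{y,y'}[\exp(\theta|\rho|)]
  \leq 2\alpha^2 \cosh(\theta/m)^m
  \leq 2\alpha^2 \exp\left(\frac{\theta^2}{2m}\right) \leq 15\alpha^2 \,.
\]
Therefore $\bP[Y > 0] \geq \bE[Y]^2/\bE[Y^2] \geq 1/15$.
\end{proof}

\begin{lemma}
\label{lemma:ignore}
Let $c$ be a constant and $b \geq 1$. Let $(E_i)$ be a finite family of subsets of
$\pmset^n$ such that, for every $m \geq 2$, each $m$-cube hits $E_i$ for at most
$bm^c$ indices $i$. Then for every $\epsilon$ there is a set $I$ of at most
$b \cdot \poly(\log(b/\epsilon))$ indices with
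$\sum_{i \notin I} \mu(E_i) \leq \epsilon$. The implied constant depends only on
$c$.
\end{lemma}
\begin{proof}
Let $j \geq 2$ and consider the expected number of sets hit by a random
$j^2$-cube. By Lemma \ref{lemma:hitting}, at most $15bj^{2c}$ indices have
$\mu(E_i) \geq 2^{-j}$. For $I = \{ i : \mu(E_i) \geq 2^{-j_0} \}$ we get
$|I| \leq 15bj_0^{2c}$ and
\[
  \sum_{i \notin I} \mu(E_i) \leq \sum_{j > j_0} 15bj^{2c} \cdot 2^{1-j}
  = O(b\,2^{-j_0/2}) \,,
\]
which is at most $\epsilon$ for some $j_0 = O(\log(b/\epsilon))$.
\end{proof}

\subsection{A Bound on the Number of Rings}
\begin{definition}[Rings]
For a polynomial $p$ and $j \in \bZ$, the $j$th \emph{ring} of $p$ is
$\cR_j(p) = \{ x : 2^{j-1} < |p(x)| \leq 2^j \}$.
\end{definition}

\begin{lemma}
\label{lemma:rings}
For every $p$ of degree $d$ and every $\epsilon$, there is a set $I$ of
$\poly(\log(1/\epsilon))$ integers such that
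$\sum_{j \notin I} \mu(\cR_j(p)) \leq \epsilon$.
\end{lemma}
\begin{proof}
Let $\psi$ be an $m$-cube, $g = p \circ \psi$, and $N = (m+1)^d$. List the points
$y \in \pmset^m$ in nondecreasing order of $|g(y)|$, and call $y$ a \emph{pivot} if
$\phi(y)$ is not in the span of the vectors $\phi(y')$ of the earlier points. There
are at most $N$ pivots, and the first point is one of them.

Given $y$, let $y^*$ be the last pivot that does not come after $y$. Then $\phi(y)$
is a linear combination of the vectors of the pivots up to $y^*$. These are
linearly independent $\pm1$ vectors, so by Cramer's rule the coefficients are at
most $N!$ in absolute value. Hence
\[
  |g(y^*)| \leq |g(y)| \leq N \cdot N! \cdot |g(y^*)| \,.
\]
It follows that $\psi$ hits at most $N(2 + \log(N \cdot N!)) = \poly(m)$ rings.
Now apply Lemma \ref{lemma:ignore} to the nonempty rings.
\end{proof}

\section{An Extension Theorem for Low Dimensions}
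\label{section:low dimension}
In this section the bounds are quasi-polynomial in $n$. Until Corollary
\ref{cor:low dimension} we work on $\zo^n$, and we do so again in
\S\ref{subsection:consistency}. The change of variables does not affect degrees. An
\emph{integer polynomial} on $\zo^n$ is an integer combination of the monomials
$x^U$.

\subsection{Systems and Their Generators}
\begin{definition}[System]
A \emph{system} on $\zo^n$ consists of integers $d_1,\dots,d_t \geq 0$ and, for
each $x \in \zo^n$, a finite set $A_x \subseteq \bZ^t$ of constraints. A tuple of
polynomials $F = (F_1,\dots,F_t)$ is \emph{admissible} if each $F_i$ has degree
$d_i$. It \emph{solves the system at $x$} if $\inn{u,F(x)} = 0$ for all
$u \in A_x$. Its \emph{residual} is
\[
  \res(F) = \max_x \max_{u \in A_x} |\inn{u,F(x)}| \,,
\]
where an empty maximum is 0. The system has \emph{degree $e$} if every
$d_i \leq e$. For an integer $k \geq 2$, it has \emph{size $k$} if $t \leq k$,
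$n \leq 2^k$, and all entries of all constraints are at most $2^k$ in absolute
value.
\end{definition}

\begin{definition}[Generator]
For an integer $c \geq 0$, a \emph{generator of order $c$} is a $t$-tuple $v$ of
integer polynomials whose $i$th entry has degree $d_i - c$. Thus $mv$ is admissible
for every real polynomial $m$ of degree $c$.
\end{definition}

\begin{theorem}
\label{thm:generators}
For every $e \geq 0$ there is an integer $C_e$ such that the following holds for
every system of degree $e$ and size $k$, with $K = k^{C_e}$. There are a set $X$
with $\mu(X) \leq 2^{-k}$ and at most $K$ generators $v_s$, of orders $c_s$ and with
$\norm{v_s}_\infty \leq 2^K$, such that:
\begin{enumerate}
\item Each $v_s$ solves the system at every $x \notin X$; and
\item Every admissible $F$ can be written as $F = \sum_s m_s v_s + r$, where $m_s$
  is a real polynomial of degree $c_s$ and $\norm{r}_\infty \leq 2^K \res(F)$.
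\end{enumerate}
\end{theorem}
The set $X$ and the generators do not depend on $F$, and the remainder $r$ is
automatically admissible.

\subsection{Lowering the Degree}
The induction rests on the next lemma. It says that a polynomial which is bounded
on a dense set is, up to a small remainder, a short sum of products, in which one
factor is a fixed integer polynomial and the other has lower degree. We postpone
its proof to \S\ref{subsection:consistency}.

\begin{lemma}
\label{lemma:products}
Let $e \geq 1$ and assume Theorem \ref{thm:generators} for degree $e-1$. Let
$k \geq 2$ be an integer, $n \leq 2^k$, and $S \subseteq \zo^n$ with
$\mu(S) \geq 2^{-k}$. Then there are $\poly(k)$ pairs $(w_s,c_s)$, one of which is
$(1,e-1)$, such that:
\begin{enumerate}
\item $0 \leq c_s \leq e-1$, and $w_s$ is an integer polynomial of degree $e-c_s$
  with $\norm{w_s}_\infty \leq 2^{\poly(k)}$; and
\item Every $p$ of degree $e$ can be written as $p = \sum_s m_s w_s + r$, where
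  $m_s$ has degree $c_s$ and
  $\norm{r}_\infty \leq 2^{\poly(k)} \max_{x \in S}|p(x)|$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:generators}]
\textbf{Base case:} When $e=0$, an admissible $F$ is a constant vector. Let the
rows of $M$ be a maximal linearly independent subset of $\bigcup_x A_x$.
Proposition \ref{prop:cramer} gives $F = Z(F/\Delta) + B(MF)/\Delta$. The columns
of $Z$ are generators of order 0 that solve the system everywhere, and the entries
of $MF$ are bounded by $\res(F)$. So the theorem holds with $X = \emptyset$.

\textbf{Inductive step:} Let $e \geq 1$. For a constraint $u$, let
$S_u = \{x : u \in A_x\}$. Call $u$ \emph{popular} if $\mu(S_u) \geq 2^{-k_1}$,
where $k_1 = k(k+2)+k+1$. There are at most $2^{k(k+2)}$ distinct constraints, so
the union $X_1$ of the sets $S_u$ over unpopular $u$ has $\mu(X_1) \leq 2^{-k-1}$.

Split each $t$-tuple as $F = (F^+,F^-)$, where $F^+$ holds the entries with
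$d_i = e$. Choose popular constraints $u_1,u_2,\dots$ (at most $t$ of them) such
that the $u_j^+$ form a basis of the span of $\{u^+ : u \text{ popular}\}$. Let $M$
have rows $u_j^+$, and take $\Delta,B,Z$ from Proposition \ref{prop:cramer}. The
columns of $Z$, padded with zeros, are generators of order $e$. They are orthogonal
to every popular constraint, so they solve the system outside $X_1$.

Apply Lemma \ref{lemma:products} to each $S_{u_j}$, with parameter $k_1$, to get
pairs $(w_{js},c_{js})$. Let $F$ be admissible. The polynomial $\inn{u_j,F}$ has
degree $e$ and is bounded by $\res(F)$ on $S_{u_j}$. It differs from $(MF^+)_j$ by a
polynomial of degree $e-1$, which can be absorbed using the pair $(1,e-1)$. As
$|\Delta| \geq 1$, we get
\[
  (MF^+)_j/\Delta = \sum_s m_{js}w_{js} + r_j \,, \qquad
  \norm{r_j}_\infty \leq 2^{\poly(k)}\res(F) \,,
\]
where $m_{js}$ has degree $c_{js}$. Form the tuple $F' = ((m_{js})_{j,s}, F^-)$. Its
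entries have degree bounds $d'_l \leq e-1$, namely the $c_{js}$ and the bounds $d_i$
for $F^-$. Let $\Lambda(x)$ be the matrix of the linear map
\[
  \big((\xi_{js})_{j,s},\, \xi^-\big) \longmapsto
  \Big( B \big(\textstyle\sum_s \xi_{js} w_{js}(x)\big)_j \,,\; \xi^- \Big) \,.
\]
It does not depend on $F$. Its $(i,l)$ entry is an integer polynomial of degree
$d_i - d'_l$ that is bounded by $2^{\poly(k)}$. From $\Delta I = Z + BM$ we obtain
\begin{equation}
\label{eq:substitution}
  F = (ZF^+/\Delta,\, 0) + \Lambda F' + r^* \,, \qquad
  \norm{r^*}_\infty \leq 2^{\poly(k)}\res(F) \,,
\end{equation}
where $r^* = (B(r_j)_j,\, 0)$.

Define a new system with degree bounds $d'_l$, where
$A'_x = \{\Lambda(x)^\top u : u \in A_x\}$ for $x \notin X_1$ and
$A'_x = \emptyset$ for $x \in X_1$. It has degree $e-1$ and size $k'$, for some
$k' = \poly(k)$ with $k' \geq k+1$. For $x \notin X_1$, the first term of
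\eqref{eq:substitution} is orthogonal to $A_x$. So the residual of $F'$ in the new
system is at most $2^{\poly(k)}\res(F)$.

By induction the new system has an exceptional set $X_2$ with
$\mu(X_2) \leq 2^{-k-1}$ and $\poly(k)$ generators $v'_s$, of orders $c'_s$. Each
$\Lambda v'_s$ is a generator of order $c'_s$ for the original system, because
$(d_i - d'_l) + (d'_l - c'_s) = d_i - c'_s$. It is bounded by $2^{\poly(k)}$ and
solves the original system outside $X = X_1 \cup X_2$. We take these generators
together with the padded columns of $Z$. Substituting $F' = \sum_s m'_s v'_s + r'$
into \eqref{eq:substitution} gives the required expression for $F$. Its remainder
is $\Lambda r' + r^*$, which is bounded by $2^{\poly(k)}\res(F)$.
\end{proof}

The rest of the paper uses only the following consequence.

\begin{corollary}
\label{cor:low dimension}
Let $k \geq 2$ be an integer, $n \leq 2^k$, and $S \subseteq \pmset^n$. For every
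$P : \pmset^n \to \bR^\nu$ of degree $d$ there is
$\hat P : \pmset^n \to \bR^\nu$ of degree $d$ such that
\[
  \mu\{ x \in S : \hat P(x) \neq P(x) \} \leq 2^{-k}
  \qquad\text{and}\qquad
  \max_x \norm{\hat P(x)} \leq 2^{\poly(k)} \max_{x \in S}\norm{P(x)} \,.
\]
The bound does not depend on $\nu$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:generators} to the system with $t=1$, $d_1 = d$, and
$A_x = \{1\}$ for $x \in S$, with no other constraints. The generators vanish on
$S \setminus X$. So every scalar polynomial of degree $d$ that is bounded by 1 on
$S$ agrees on $S \setminus X$ with its remainder, which has degree $d$ and is bounded
by $2^K$ everywhere.

By Proposition \ref{prop:spanner} there are at most $(n+1)^d$ points $z_j \in S$,
with $\phi(z_j)$ linearly independent, such that
$\phi(x) = \sum_j p_j(x)\phi(z_j)$ and $|p_j(x)| \leq 1$ for all $x \in S$. Each
coefficient $p_j(x)$ is a linear function of $\phi(x)$, so it is given by a
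polynomial of degree $d$. Let $r_j$ be its remainder. Since $P = \sum_j p_j P(z_j)$
on $S$, we may take $\hat P = \sum_j r_j P(z_j)$.
\end{proof}

\subsection{Consistency and the Proof of Lemma \ref{lemma:products}}
\label{subsection:consistency}
Fix $e,k,S$ as in the lemma. For $L \subseteq [n]$, an \emph{$L$-fiber} is a subcube
obtained by fixing all coordinates outside $L$, and a polynomial is \emph{$L$-free}
if it does not depend on $x_L$. Write $\osc_L(g)$ for the maximum of $|g(x)-g(x')|$
over pairs $x,x' \in S$ in a common $L$-fiber. For $1 \leq a \leq e$ define the
vector space
\[
  V_L^a = \{ g \text{ of degree } a : \osc_L(g) = 0 \} \,.
\]
This space can only shrink when $L$ grows, and can only grow when $S$ shrinks.

Let $\ell_0 = e2^e(k+1)$. For $j = 0,\dots,e$, let $k_j$ be the least integer with
\[
  k_j \geq (\ell_j+1)^e
  \qquad\text{and}\qquad
  2^{k_j} \geq (e+1)\,2^{k+1}(n+1)^{\ell_j+e} \,,
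\]
and put $K_j = k_j^{C_{e-1}}$ and $\ell_{j+1} = \ell_j + eK_j$. Since $n \leq 2^k$,
all of these numbers are $\poly(k)$.

\textbf{Pruning.} We first arrange that $S$ has the following property.
\begin{itemize}
\item[$(*)$] Let $0 \leq j \leq e$ and $|L| \leq \ell_j$. If $g$ has degree $e$ and
  is constant on $S \cap \Phi$ for all but at most a $2^{-k_j}$ fraction of the
  $L$-fibers $\Phi$, then $g \in V_L^e$.
\end{itemize}
As long as some $(j,L,g)$ violates $(*)$, delete from $S$ the fibers $\Phi$ for which
$g$ is not constant on $S \cap \Phi$. This removes measure at most $2^{-k_j}$,
increases $\dim V_L^e$, and shrinks none of the spaces $V_{L'}^e$. So each pair
$(j,L)$ is used at most $(n+1)^e$ times, and the total measure removed is at most
$\sum_j (n+1)^{\ell_j+e}2^{-k_j} \leq 2^{-k-1}$. It suffices to prove the conclusion
of the lemma for the smaller set. From now on, $S$ satisfies $(*)$ and
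$\mu(S) \geq 2^{-k-1}$.

\begin{claim}
\label{claim:fibers}
Let $0 \leq j \leq e$, $|L| \leq \ell_j$, and $1 \leq a \leq e$. There are at most
$K_j$ integer polynomials $v_s \in V_L^{a-c_s}$, where $0 \leq c_s \leq a-1$ and
$\norm{v_s}_\infty \leq 2^{\poly(k)}$, such that every $g$ of degree $a$ can be
written as
\[
  g = g_\emptyset + \sum_s m_s v_s + r \,, \qquad
  \norm{r}_\infty \leq 2^{\poly(k)}\osc_L(g) \,,
\]
where $g_\emptyset$ is $L$-free of degree $a$ and $m_s$ is $L$-free of degree $c_s$.
\end{claim}
\begin{proof}
Write $x = (z,y)$ with $z = x_L$, and expand $g = \sum_U z^U g_U(y)$ over
$U \subseteq L$ with $|U| \leq a$. Then $g_U$ has degree $a-|U|$. Consider the system
on the $y$-cube with one entry for each nonempty $U$, with degree bound $a-|U|$, and
with constraints
\[
  A_y = \big\{ (z^U - \tilde z^U)_{U \neq \emptyset} :
  (z,y),(\tilde z,y) \in S \big\} \,.
\]
It has degree $e-1$ and size $k_j$, and the residual of $(g_U)_{U \neq \emptyset}$ is
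exactly $\osc_L(g)$. Apply Theorem \ref{thm:generators} in degree $e-1$, and turn
each tuple $(h_U)$ back into the polynomial $\sum_{U \neq \emptyset} z^U h_U(y)$.
This gives the stated decomposition. Generators of order at least $a$ are zero and
can be dropped. A generator of order $c_s \leq a-1$ becomes a polynomial $v_s$ of
degree $a-c_s$ that is constant on $S \cap \Phi$ for all but at most a $2^{-k_j}$
fraction of the $L$-fibers $\Phi$. By $(*)$, $v_s \in V_L^{a-c_s}$.
\end{proof}

Claim \ref{claim:fibers} says nothing about $g_\emptyset$. To reach its top
coefficients we would like to take differences along subcubes inside $S$. These
need not exist, but they do if a few coordinates are allowed to vary freely.

\begin{definition}[Lifted Cube]
Given $J \subseteq [n]$ and a nonempty $T \subseteq [n] \setminus J$, a \emph{lifted
$T$-cube} is a map $Q : \zo^T \to S$ whose image lies in a single
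$(J \cup T)$-fiber and which satisfies $Q(y)_T = y$ for all $y$. Its
\emph{dimension} is $|T|$. For a function $g$ we write
\[
  D_Q g = \sum_{y \in \zo^T} (-1)^{|T|-|y|} g(Q(y)) \,,
\]
where $|y|$ is the number of ones in $y$.
\end{definition}

\begin{claim}
\label{claim:lifted}
There is a set $J$ with $|J| \leq \ell_0$ such that a lifted $T$-cube exists for
every $T \subseteq [n] \setminus J$ with $1 \leq |T| \leq e$.
\end{claim}
\begin{proof}
Let $S_J$ be the union of the $J$-fibers that meet $S$. If there is no lifted
$T$-cube, then in each $(J \cup T)$-fiber at least one of the $2^{|T|}$ $J$-fibers
misses $S$. Hence $\mu(S_J) \leq (1-2^{-e})\mu(S_{J \cup T})$. Start from
$J = \emptyset$ and add such sets $T$ to $J$ for as long as possible. Since
$\mu(S_\emptyset) \geq 2^{-k-1}$, there are at most $2^e(k+1)$ steps.
\end{proof}

Fix this set $J$ for the rest of the proof.

\begin{definition}[Consistency]
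For $1 \leq a \leq e$, let $\cC_a$ be the space of polynomials $g$ of degree $a$ such
that $D_Q g = D_{Q'} g$ whenever $Q,Q'$ are lifted $T$-cubes for the same set $T$ of
size $a$. We call these polynomials \emph{consistent}.
\end{definition}

Two facts are immediate for a lifted $T$-cube $Q$ of dimension $a$.
\begin{enumerate}
\item[(i)] If $g$ is $J$-free of degree $a$, then $D_Q g$ is the coefficient of $x^T$
  in $g$. In particular $g \in \cC_a$.
\item[(ii)] If $J \cup T \subseteq L$ and $\osc_L(g) = 0$, then $g$ is constant on
  the image of $Q$, so $D_Q g = 0$.
\end{enumerate}
The next claim shows that consistency survives multiplication.

\begin{claim}
\label{claim:multiply}
For every $g \in \cC_a$ there is a polynomial $\tilde g$, with $g - \tilde g$ being
$J$-free of degree $a$, such that the following holds. If $a \leq b \leq e$ and $m$
is $J$-free of degree $b-a$, then $D_Q(m\tilde g) = 0$ for every lifted cube $Q$ of
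dimension $b$, and $mg \in \cC_b$. Moreover,
$\norm{\tilde g}_\infty \leq (1+(2n)^a)\norm{g}_\infty$, and $\tilde g$ is an integer
polynomial if $g$ is.
\end{claim}
\begin{proof}
For each $T \subseteq [n] \setminus J$ of size $a$, let $\gamma_T$ be the common value
of $D_Q g$ over lifted $T$-cubes. Put $\tilde g = g - \sum_T \gamma_T x^T$. The last
sentence of the claim holds because $\gamma_T$ is a signed sum of $2^a$ values of
$g$. By (i), $D_Q \tilde g = 0$ for every lifted cube of dimension $a$.

Let $Q$ be a lifted cube of dimension $b$. Each of its $a$-dimensional faces is a
lifted cube of dimension $a$. So all differences of order $a$ of the function
$y \mapsto \tilde g(Q(y))$ vanish, and this function has degree $a-1$. Since $m$ is
$J$-free, $y \mapsto m(Q(y))$ is a restriction of $m$ and has degree $b-a$. The
product of the two has degree $b-1$, so $D_Q(m\tilde g) = 0$. Finally,
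$m(g - \tilde g)$ is $J$-free of degree $b$, so $mg \in \cC_b$ by (i).
\end{proof}

Consistency involves all sets $T$, but a few coordinates are enough to enforce it.

\begin{claim}
\label{claim:few coordinates}
There are sets $J = L_0 \subseteq L_1 \subseteq \dots \subseteq L_e$ such that
$|L_a| \leq \ell_a$ and $V_{L_a}^a \subseteq \cC_a$ for each $1 \leq a \leq e$.
\end{claim}
\begin{proof}
Suppose $L_0,\dots,L_{a-1}$ have been chosen, and let $L = L_{a-1}$. Apply Claim
\ref{claim:fibers} in degree $a$ with $j = a-1$. Every $g \in V_L^a$ then equals
$g_\emptyset + \sum_s m_s v_s$, with no remainder. By (i), $g_\emptyset \in \cC_a$.
If $c_s \geq 1$ then
\[
  v_s \in V_L^{a-c_s} \subseteq V_{L_{a-c_s}}^{a-c_s} \subseteq \cC_{a-c_s} \,,
\]
so $m_s v_s \in \cC_a$ by Claim \ref{claim:multiply}. If $c_s = 0$ then $m_s$ is a
constant. Therefore the quotient $(V_L^a + \cC_a)/\cC_a$ has dimension at most
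$K_{a-1}$.

If the quotient is nonzero, there are $g \in V_L^a$, a set $T$ of size $a$, and lifted
$T$-cubes $Q,Q'$ with $D_Q g \neq D_{Q'} g$. The linear functional $D_Q - D_{Q'}$
vanishes on $\cC_a$, and by (ii) on $V_{L \cup T}^a$, but not on $g$. So replacing
$L$ by $L \cup T$ strictly decreases the dimension of the quotient. After at most
$K_{a-1}$ such steps the quotient is zero. The resulting set $L_a$ has size at most
$\ell_{a-1} + eK_{a-1} = \ell_a$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:products}]
Apply Claim \ref{claim:fibers} with $L = L_e$ and $a = j = e$. By Claim
\ref{claim:few coordinates}, each $v_s$ lies in $\cC_{e-c_s}$. Let $w_s = \tilde v_s$
be given by Claim \ref{claim:multiply} with $a = e-c_s$. Our list consists of the
pairs $(w_s,c_s)$ and the pair $(1,e-1)$, so the first conclusion holds.

Let $p$ have degree $e$ and put $\sigma = \max_{x \in S}|p(x)|$, so that
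$\osc_L(p) \leq 2\sigma$. Claim \ref{claim:fibers} gives
\[
  p = \sum_s m_s w_s + h + r \,, \qquad \norm{r}_\infty \leq 2^{\poly(k)}\sigma \,,
\]
where $h = p_\emptyset + \sum_s m_s(v_s - w_s)$ is $J$-free of degree $e$. Let
$T \subseteq [n] \setminus J$ have size $e$, and take a lifted $T$-cube $Q$ from Claim
\ref{claim:lifted}. By Claim \ref{claim:multiply}, $D_Q(m_s w_s) = 0$ for every $s$.
So by (i), the coefficient of $x^T$ in $h$ is $D_Q p - D_Q r$. The image of $Q$ lies
in $S$, so this is at most $2^e(\sigma + \norm{r}_\infty)$ in absolute value. There
are at most $n^e$ such monomials, and we move them into the remainder. What is left
of $h$ has degree $e-1$ and is the multiplier for the pair $(1,e-1)$.
\end{proof}

\section{An Approximator for General PTFs}
\label{section:general}
We return to $\pmset^n$, with $n$ arbitrary. Three steps remain:
\begin{enumerate}
\item (Subsection \ref{subsection:coordinates}.) Find $\poly(1/\epsilon)$ coordinates
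  that control the magnitude of a polynomial.
\item (Subsection \ref{subsection:extension}.) Apply Corollary
  \ref{cor:low dimension} on those coordinates to prove the Extension Theorem.
\item (Subsection \ref{subsection:rescaling}.) Use the Extension Theorem to rescale
  the rings, and round the result.
\end{enumerate}

\subsection{Finding the Important Coordinates}
\label{subsection:coordinates}
The regularity lemma of \cite{DSTW14} selects coordinates adaptively, with a decision
tree that may involve exponentially many coordinates in total. We need a single small
set. The statement allows vector-valued polynomials so that we can apply it
inductively to the gradient.

\begin{lemma}
\label{lemma:coordinates}
Let $P : \pmset^n \to \bR^\nu$ have degree $d$ and write $G(x) = \norm{P(x)}^2$. For
every $\epsilon$ there is a set $H$ of $\poly(1/\epsilon)$ coordinates such that,
with probability at least $1-\epsilon$ over $x$,
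\[
  \bE[\, G \mid x_H \,] \leq \poly(1/\epsilon) \cdot G(x) \,.
\]
The bounds do not depend on $n$ or $\nu$.
\end{lemma}

Write $g_i(x) = \norm{\partial_i P(x)}^2$. The functions $G$ and $g_i$ are nonnegative
polynomials of degree $2d$.

\begin{claim}
\label{claim:gradient}
Let $d \geq 1$. For every $\epsilon$ there is a set $H_1$ of $\poly(1/\epsilon)$
coordinates such that $\sum_{i \notin H_1} g_i(x) \leq \poly(1/\epsilon) \cdot G(x)$
with probability at least $1-\epsilon$.
\end{claim}
\begin{proof}
Let $\kappa = 81^{-d}/2$ and $\eta = \kappa\epsilon/12$. Let $T \subseteq [n]$ contain
each coordinate independently with probability $\rho \in (0,1)$, to be chosen, and
obtain $x'$ from $x$ by resampling the coordinates in $T$.

\emph{A random set of derivatives is small.} Let $I$ be given by Lemma
\ref{lemma:rings} for $G$ and $\eta$. Suppose that $G(x) = 0$ or $x \in \cR_j(G)$ for
some $j \in I$. If $G(x') > 2G(x)$, then $G(x) \leq \theta < G(x')$ for some
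$\theta \in \{0\} \cup \{2^j : j \in I\}$. Applying Proposition \ref{prop:noise} to
each of the PTFs $\sign(\theta - G)$ gives
\[
  \bP[G(x') > 2G(x)] \leq \eta + (|I|+1) \cdot O(\rho^{1/3}) \leq 2\eta
\]
for a suitable $\rho$ with $1/\rho = \poly(1/\epsilon)$.

Let $\bar G = \bE[G(x') \mid x,T]$, which depends only on $T$ and the coordinates of
$x$ outside $T$. The 2-norm of a function is at least its mean, so Proposition
\ref{prop:pz} gives $\bP[G(x') \geq \bar G/2 \mid x,T] \geq \kappa$. Hence
$\bP[\bar G > 4G(x)] \leq 2\eta/\kappa$. Given $T$ and the coordinates outside $T$,
the mean of $\sum_{i \in T} g_i(x)$ is at most $d\bar G$ by \eqref{eq:poincare}. By
Markov's inequality,
\begin{equation}
\label{eq:random derivatives}
  \bP_{x,T}\Big[ \sum_{i \in T} g_i(x) > \frac{4d}{\eta} G(x) \Big]
  \leq \frac{2\eta}{\kappa} + \eta \leq \frac{\epsilon}{4} \,.
\end{equation}

\emph{All but the largest derivatives are small.} Let $\ell = \lceil 8/\rho \rceil$,
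and let $\tau(x)$ be the sum of the numbers $g_i(x)$ after the $\ell$ largest are
removed. We claim that, for each fixed $x$,
\[
  \bP_T\Big[ \sum_{i \in T} g_i(x) \geq \rho\tau(x)/2 \Big] \geq 1/2 \,.
\]
This is trivial if $\tau(x) = 0$. Otherwise let $g^*$ be the $\ell$th largest number,
$\beta_i = \min(g_i(x),g^*)$, and $\beta = \sum_i \beta_i = \ell g^* + \tau(x)$. The
sum $\sum_{i \in T}\beta_i$ has mean $\rho\beta$ and variance at most
$\rho g^*\beta \leq \rho\beta^2/\ell$. By Chebyshev's inequality it is below
$\rho\beta/2$ with probability at most $4/(\rho\ell) \leq 1/2$, as claimed. Together
with \eqref{eq:random derivatives} this gives
\begin{equation}
\label{eq:tail}
  \bP\Big[ \tau(x) > \frac{8d}{\rho\eta} G(x) \Big] \leq \frac{\epsilon}{2} \,.
\end{equation}

\emph{The large derivatives lie in a fixed set.} Let $E_i = \{x : g_i(x) > \tau(x)\}$
and let $\psi$ be an $m$-cube. The functions $g_i \circ \psi$ span a space of
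dimension at most $(m+1)^{2d}$. Apply Proposition \ref{prop:spanner} to them to get a
set of indices $I_1$, apply it to the remaining functions to get $I_2$, and so on up
to $I_{\ell+1}$. These sets are disjoint and each has size at most $(m+1)^{2d}$.

Suppose $i$ is in none of them and $x$ is in the image of $\psi$. Since the $g_j$ are
nonnegative, $g_i(x) \leq \sum_{j \in I_s} g_j(x)$ for every $s$. Some $I_s$ avoids
the indices of the $\ell$ largest numbers $g_j(x)$, so $g_i(x) \leq \tau(x)$. Thus
$\psi$ hits $E_i$ for at most $(\ell+1)(m+1)^{2d}$ indices $i$.

By Lemma \ref{lemma:ignore} there is a set $H_1$ of size $\poly(1/\epsilon)$ such
that, with probability at least $1-\epsilon/2$, we have $g_i(x) \leq \tau(x)$ for all
$i \notin H_1$. In that case $\sum_{i \notin H_1} g_i(x) \leq (\ell+1)\tau(x)$, and
\eqref{eq:tail} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:coordinates}]
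We use induction on $d$. For $d=0$ take $H = \emptyset$. For $d \geq 1$, take $H_1$
from Claim \ref{claim:gradient} with error $\epsilon/4$. The vector-valued polynomial
$(\partial_i P)_{i \notin H_1}$ has degree $d-1$ and squared norm
$G' = \sum_{i \notin H_1} g_i$. Let $H_2$ be the set given for it by induction, with
error $\epsilon/4$, and let $H = H_1 \cup H_2$.

Write $\bar P = \bE[P \mid x_H]$ and $Y = \bE[\norm{P - \bar P}^2 \mid x_H]$. By
\eqref{eq:poincare}, $Y \leq \bE[G' \mid x_H]$. Each of the following fails with
probability at most $\epsilon/4$, the last two by Markov's inequality:
\begin{align*}
  G'(x) &\leq \poly(1/\epsilon)\, G(x) \,, &
  \bE[G' \mid x_{H_2}] &\leq \poly(1/\epsilon)\, G'(x) \,, \\
  \bE[G' \mid x_H] &\leq (4/\epsilon)\, \bE[G' \mid x_{H_2}] \,, &
  \norm{P(x) - \bar P}^2 &\leq (4/\epsilon)\, Y \,.
\end{align*}
When all four hold, $Y \leq \poly(1/\epsilon)\,G(x)$, and so
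\[
  \bE[G \mid x_H] = \norm{\bar P}^2 + Y \leq 2G(x) + (8/\epsilon + 1)Y
  \leq \poly(1/\epsilon)\, G(x) \,. \qedhere
\]
\end{proof}

\subsection{The Extension Theorem}
\label{subsection:extension}
\textbf{Theorem \ref{thm:extension}.} \emph{For every $p$ of degree $d$ and every
$\epsilon$, there is a polynomial $r$ of degree $d$ such that
$\norm{r}_2 \leq 2^{\poly(\log(1/\epsilon))}$ and
$\bP[\,|p(x)| \leq 1,\ r(x) \neq p(x)\,] \leq \epsilon$.}
\begin{proof}
By Lemma \ref{lemma:coordinates} there are a set $H$ and a number $A$, with $|H|$ and
$A$ both $\poly(1/\epsilon)$, such that $\bE[p^2 \mid x_H] \leq A\,p(x)^2$ with
probability at least $1-\epsilon/2$. Write $x = (z,y)$ with $z = x_H$, and expand
$p(z,y) = \sum_U p_U(z) y^U$. For $0 \leq j \leq d$, the vector-valued polynomial
$P_j = (p_U)_{|U|=j}$ on $\pmset^H$ has degree $d-j$. Let
\[
  S = \Big\{ z \in \pmset^H : \sum_j \norm{P_j(z)}^2 \leq A \Big\} \,.
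\]
The sum is equal to $\bE[p^2 \mid z]$, so
$\bP[\,|p(x)| \leq 1,\ z \notin S\,] \leq \epsilon/2$.

Choose an integer $k = O(\log(1/\epsilon))$ with $|H| \leq 2^k$ and
$(d+1)2^{-k} \leq \epsilon/2$. Apply Corollary \ref{cor:low dimension} to $S$ and each
$P_j$, in degree $d-j$, to get $\hat P_j = (\hat p_U)_{|U|=j}$. Put
$r(z,y) = \sum_U \hat p_U(z) y^U$, which has degree $d$. For all $z \in S$ outside a
set of measure at most $\epsilon/2$, we have $r(z,y) = p(z,y)$ for every $y$. Finally,
\[
  \norm{r}_2^2 = \sum_j \bE\big[\norm{\hat P_j(z)}^2\big]
  \leq (d+1)\,A\, 2^{\poly(k)} \,. \qedhere
\]
\end{proof}

\subsection{Rescaling the Rings}
\label{subsection:rescaling}
\textbf{Theorem \ref{thm:margin}.} \emph{For every degree-$d$ PTF $f$ and every
$\epsilon$, there is a polynomial $q$ of degree $d$ such that
$\norm{q}_2 \leq 2^{\poly(\log(1/\epsilon))}$ and
$\bP[f(x)q(x) \geq 1] \geq 1-\epsilon$.}
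\begin{proof}
Let $f = \sign(p)$. After adding a small positive constant to $p$ we may assume that
it has no zeros, so its rings cover the cube. By Lemma \ref{lemma:rings} there are
indices $j_1 < \dots < j_b$, with $b = \poly(\log(1/\epsilon))$, whose rings have total
measure at least $1-\epsilon/3$.

For each $t \in [b]$, apply Theorem \ref{thm:extension} to $2^{-j_t}p$ with error
$\epsilon/(3b)$, and call the result $r_t$. Since
$\log(3b/\epsilon) = O(\log(1/\epsilon))$, we have $\norm{r_t}_2 \leq W_0$ for some
$1 \leq W_0 \leq 2^{\poly(\log(1/\epsilon))}$. Define
\[
  W_1 = W_0\sqrt{3b/\epsilon} \,, \qquad \lambda = 8W_1 \,, \qquad
  q = \sum_{t=1}^b \lambda^t r_t \,.
\]
Then $q$ has degree $d$ and
$\norm{q}_2 \leq b\lambda^b W_0 \leq 2^{\poly(\log(1/\epsilon))}$.

Each of the following conditions fails with probability at most $\epsilon/3$, the last
by Markov's inequality applied to each $r_s^2$:
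\begin{enumerate}
\item $x \in \cR_{j_t}(p)$ for some $t \in [b]$;
\item For every $s$ with $|p(x)| \leq 2^{j_s}$, we have $r_s(x) = 2^{-j_s}p(x)$;
\item For every $s$, $|r_s(x)| \leq W_1$.
\end{enumerate}
Suppose all three hold. By the first two, $f(x)r_t(x) > 1/2$, and $f(x)r_s(x) > 0$ for
$s > t$. Using the third for $s < t$,
\[
  f(x)q(x) \geq \frac{\lambda^t}{2} - W_1\sum_{s<t}\lambda^s
  \geq \frac{\lambda^t}{2} - 2W_1\lambda^{t-1} = \frac{\lambda^t}{4} \geq 1 \,.
  \qedhere
\]
\end{proof}

\textbf{Theorem \ref{thm:weights}.} \emph{Every degree-$d$ PTF $f$ agrees, on at least
a $1-\epsilon$ fraction of $\pmset^n$, with the sign of an integer polynomial of degree
$d$ and weight at most $n^d \cdot 2^{\poly(\log(1/\epsilon))}$.}
\begin{proof}
Take $q$ from Theorem \ref{thm:margin} with error $\epsilon/2$. Let $N = (n+1)^d$ and
$\gamma = \sqrt{N/\epsilon}$, and obtain $q^*$ by rounding each coefficient of
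$\gamma q$ to the nearest integer. Then $\norm{q^* - \gamma q}_2^2 \leq N/4$, so
$|q^*(x) - \gamma q(x)| < \gamma$ with probability at least $1-\epsilon/4$. If also
$f(x)q(x) \geq 1$, then $f(x)q^*(x) > 0$. The weight of $q^*$ is
\[
  \norm{q^*}_2^2 \leq 2\gamma^2\norm{q}_2^2 + N/2
  \leq n^d \cdot 2^{\poly(\log(1/\epsilon))} \,. \qedhere
\]
\end{proof}

We close by returning to centers of mass. In degree $d$, the center of mass of $f$ is
the vector $\bE[f(x)\phi(x)]$. The inner product argument behind Chow's theorem and the
width bound of \cite{Har19} now shows that, once a small set is deleted, the distance to
a PTF is at most linear in the distance between the centers of mass.

\begin{corollary}
\label{cor:centers}
For every degree-$d$ PTF $f$ and every $\epsilon$, there is a set $\Omega$ with
$\mu(\Omega) \geq 1-\epsilon$ such that every $g : \pmset^n \to [-1,1]$ satisfies
\[
  \bE\big[\mathbf{1}_\Omega\,|f-g|\big] \leq 2^{\poly(\log(1/\epsilon))} \cdot
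  \big\| \bE[\mathbf{1}_\Omega f \phi] - \bE[\mathbf{1}_\Omega\, g \phi] \big\| \,.
\]
\end{corollary}
\begin{proof}
Take $q = \inn{w,\phi}$ from Theorem \ref{thm:margin}, so $\norm{w} = \norm{q}_2$, and
let $\Omega = \{fq \geq 1\}$. On $\Omega$ we have $|f-g| \leq (f-g)q$. So the left side
is at most $\inn{w, \bE[\mathbf{1}_\Omega (f-g)\phi]}$, and the Cauchy--Schwarz
inequality finishes the proof.
\end{proof}

\begin{remark}
\label{remark:chow}
Corollary \ref{cor:centers} does not give a quasi-polynomial version of the robust Chow
theorem of \cite{DK19}, in which the centers of mass are taken over the whole cube. The
deleted set may have measure much larger than $1/\norm{q}_2$, so its contribution may
cancel that of $\Omega$. An approximator is free to ignore this set.
\end{remark}

\begin{thebibliography}{ABPSS24}

\bibitem[ABPSS24]{ABPSS24}
Prashanth Amireddy, Amik Raj Behera, Manaswi Paraashar, Srikanth Srinivasan, and Madhu
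Sudan.
\newblock Local correction of linear functions over the Boolean cube.
\newblock In {\em STOC}, 2024. arXiv:2403.20305.

\bibitem[DDFS14]{DDFS14}
Anindya De, Ilias Diakonikolas, Vitaly Feldman, and Rocco~A. Servedio.
\newblock Nearly optimal solutions for the Chow parameters problem and low-weight
approximation of halfspaces.
\newblock {\em Journal of the ACM}, 61(2), 2014.

\bibitem[DK19]{DK19}
Ilias Diakonikolas and Daniel~M. Kane.
\newblock Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic
applications).
\newblock In {\em STOC}, 2019. arXiv:1811.03491.

\bibitem[DS13]{DS13}
Ilias Diakonikolas and Rocco~A. Servedio.
\newblock Improved approximation of linear threshold functions.
\newblock {\em Computational Complexity}, 22(3), 2013.

\bibitem[DSTW14]{DSTW14}
Ilias Diakonikolas, Rocco~A. Servedio, Li-Yang Tan, and Andrew Wan.
\newblock A regularity lemma and low-weight approximators for low-degree polynomial
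threshold functions.
\newblock {\em Theory of Computing}, 10, 2014. arXiv:0909.4727.

\bibitem[Gol06]{Gol06}
Paul Goldberg.
\newblock A bound on the precision required to estimate a Boolean perceptron from its
average satisfying assignment.
\newblock {\em SIAM Journal on Discrete Mathematics}, 20(2), 2006.

\bibitem[Gre26]{Gre26}
Alexandr Grebennikov.
\newblock Optimal bound for the polynomial Littlewood--Offord problem.
\newblock arXiv:2610.08708, 2026.

\bibitem[Har19]{Har19}
Nathaniel Harms.
\newblock Testing halfspaces over rotation-invariant distributions.
\newblock In {\em SODA}, 2019.

\bibitem[H{\aa}s94]{Has94}
Johan H{\aa}stad.
\newblock On the size of weights for threshold gates.
\newblock {\em SIAM Journal on Discrete Mathematics}, 7(3), 1994.

\bibitem[Jan20]{Jan20}
Oliver Janzer.
\newblock Polynomial bound for the partition rank vs the analytic rank of tensors.
\newblock {\em Discrete Analysis}, 2020.

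\bibitem[JKSW25]{JKSW25}
Zhihan Jin, Matthew Kwan, Lisa Sauermann, and Yiting Wang.
\newblock Algebraic aspects of the polynomial Littlewood--Offord problem.
\newblock arXiv:2505.23335, 2025.

\bibitem[Kan14]{Kan14}
Daniel~M. Kane.
\newblock The correct exponent for the Gotsman--Linial conjecture.
\newblock {\em Computational Complexity}, 23(2), 2014. Numbering follows
arXiv:1210.1283.

\bibitem[LWZ20]{LWZ20}
Shachar Lovett, Kewen Wu, and Jiapeng Zhang.
\newblock Decision list compression by mild random restrictions.
\newblock In {\em STOC}, 2020.

\bibitem[Mil19]{Mil19}
Luka Mili\'cevi\'c.
\newblock Polynomial bound for partition rank in terms of analytic rank.
\newblock {\em Geometric and Functional Analysis}, 29, 2019.

\bibitem[MTT61]{MTT61}
Saburo Muroga, Iwao Toda, and Satoru Takasu.
\newblock Theory of majority decision elements.
\newblock {\em Journal of the Franklin Institute}, 271, 1961.

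\bibitem[O'D14]{OD14}
Ryan O'Donnell.
\newblock {\em Analysis of Boolean Functions}.
\newblock Cambridge University Press, 2014.

\bibitem[Pod09]{Pod09}
Vladimir~V. Podolskii.
\newblock Perceptrons of large weight.
\newblock {\em Problems of Information Transmission}, 45(1), 2009.

\bibitem[Ser07]{Ser07}
Rocco~A. Servedio.
\newblock Every linear threshold function has a low-weight approximator.
\newblock {\em Computational Complexity}, 16(2), 2007.

\bibitem[TV09]{TV09}
Terence Tao and Van Vu.
\newblock Inverse Littlewood--Offord theorems and the condition number of random discrete
matrices.
\newblock {\em Annals of Mathematics}, 169(2), 2009.

\end{thebibliography}

\appendix
\section{Appendix}
\subsection{Proofs of the Preliminaries}

\begin{proof}[Proof of Proposition \ref{prop:spanner}]
If the family spans the zero space, take the empty subfamily. Otherwise fix coordinates
on the span, and among the bases contained in the family choose one whose determinant
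is largest in absolute value. By Cramer's rule, each coefficient of a vector of the
family is the ratio of two determinants. The denominator belongs to the chosen basis,
and the numerator belongs to that basis with one member replaced by the vector. By
maximality the ratio lies in $[-1,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cramer}]
If $M$ has no rows, take $\Delta = 1$ and $Z = I$. Otherwise choose columns of $M$ that
form an invertible square matrix $M_0$, and let $\Delta = \det M_0$. Let $B$ consist of
the adjugate of $M_0$ in the rows indexed by the chosen columns, with zeros in the other
rows. Then $MB = \Delta I$, so $Z = \Delta I - BM$ satisfies $MZ = 0$. The number
$\Delta$ and the entries of $B$ are at most $k!\,2^{k^2}$ in absolute value, and the
bound on $Z$ follows.
\end{proof}

\end{document}
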